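# The algorithmic threshold of a spin glass is a topological threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known efficient algorithms for mixed $p$-spin glasses reach an energy ALG that is in general below the maximum. We show that ALG is determined by the topology of the landscape, in both spherical and Ising models. For even mixtures, the genus of the superlevel set drops from order $N$ to order $1$ exactly at ALG. For all mixtures, ALG is the best energy that a continuous algorithm can guarantee on a sphere of instances of large fixed dimension, with no assumption on the modulus of continuity. In spherical models, all persistence bars outside boundedly many extreme degrees are short, and for even mixtures the Lusternik–Schnirelmann spectrum obeys a semicircle law of radius ALG. The main tool is a deterministic theorem that turns a topological obstruction into a martingale. It also shows that every symmetric subset of a sphere with large genus contains approximate copies of all finite ultrametric configurations.

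## 1. Introduction

### 1.1 Setting

Fix a nonzero polynomial $\xi(t)=\sum_{p=2}^{\bar p}\gamma_p^2t^p$. Let $J=(J^{(p)})$ be tensors with independent standard Gaussian entries, and set
$$H(x)=N^{-1/2}\sum_p\gamma_p\langle J^{(p)},x^{\otimes p}\rangle,\qquad \mathbb E H(x)H(y)=\xi(x\cdot y)/N .$$
The configuration space $\Sigma$ is the unit sphere $S^{N-1}$ (*spherical* case) or $\{\pm N^{-1/2}\}^N$ (*Ising* case). Its convex hull is $\bar\Sigma$. The maximum of $H$ on $\Sigma$ converges to a constant OPT.

In the spherical case, the *algorithmic threshold* is
$$\mathrm{ALG}=\int_0^1\sqrt{\xi''(t)}\,dt .$$
In the Ising case it is $\mathrm{ALG}=\inf_\zeta\mathsf P(\zeta)$, the infimum over nonnegative step functions $\zeta$ on $[0,1]$, where
$$\mathsf P(\zeta)=\Phi(0,0)-\tfrac12\int_0^1t\,\xi''\zeta\,dt,\qquad \partial_t\Phi+\tfrac12\xi''\big(\partial_x^2\Phi+\zeta(\partial_x\Phi)^2\big)=0,\quad\Phi(1,x)=|x|.$$
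By $L^1$-continuity of $\mathsf P$, this is the extended Parisi formula of [AMS].

In the spherical case, the *superlevel set* is $X_E=\{x\in\Sigma:H(x)\ge E\}$. In the Ising case, $X_E$ is the union of the faces of the cube $\bar\Sigma$ all of whose vertices satisfy $H\ge E$. Its edges are the single spin flips between configurations of energy at least $E$.

The *genus* $\operatorname{gen}X$ of a compact set $X=-X$ is the least $m$ for which there is a continuous odd map $X\to S^{m-1}$. It is subadditive under unions and does not decrease under odd maps. By the Borsuk–Ulam theorem, $\operatorname{gen}S^k=k+1$.

### 1.2 Previous results

**Algorithms.** Subag [Su2] reached ALG in spherical models. Following Montanari [Mo], El Alaoui, Montanari and Sellke [AMS] reached it in Ising models, assuming that the extended Parisi functional has a minimizer.

Huang and Sellke proved that $O(1)$-Lipschitz algorithms cannot exceed ALG, for even mixtures [HS1] and for all spherical mixtures [HS2]. Their obstruction, the branching overlap gap property, is metric: above ALG there are no densely branching ultrametric trees of solutions. It applies to algorithms whose overlaps concentrate. Hardness for polynomials of degree $o(N)$ is known in pure models [GJW, HS3, Se]. On the other hand, polynomials of degree $O(N)$ find approximate maximizers with high probability [HS3].

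**Topology.** The topology of the landscape has mainly been studied through counts of critical points and the mean Euler characteristic [ABČ, AB, Su1, AG]. In *pure spherical* models the energy of a critical point essentially determines its index, and ALG is the threshold energy of [ABČ]. In that special case, Theorem 4 and the genus bounds of Theorem 1 below can be derived from this relation and classical Morse theory.

In mixed models the relation fails, and the threshold obtained by counting differs from ALG (see [HS1, §1.1]). The location of a topological transition in mixed models has been discussed heuristically in [KD].

Siu [Si] computed the persistent homology of orthogonally decomposable tensors, observed that most bars are short, and asked about general tensors and spin glasses.

### 1.3 Results

We write *w.o.p.* for "with probability at least $1-e^{-c'N}$, for some $c'>0$ and all large $N$". Theorems 1 and 2 and Corollary 3 hold in both the spherical and the Ising case.

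**Theorem 1 (topological transition).** *Let $\xi$ be even and $\varepsilon>0$. There are $K,c>0$ such that w.o.p.:*

*(a) $\operatorname{gen}X_{\mathrm{ALG}+\varepsilon}\le K$;*

*(b) there is a continuous odd map $S^{\lfloor cN\rfloor}\to X_{\mathrm{ALG}-\varepsilon}$, so that $\operatorname{gen}X_{\mathrm{ALG}-\varepsilon}>cN$.*

The next result needs no symmetry. Let $H^{(0)},H^{(1)},\dots$ be independent copies of $H$, and put $H_u=\sum_{i=0}^ku_iH^{(i)}$. For each $u\in S^k$, $H_u$ has the law of $H$. Define
$$\Lambda_k=\sup_{s:S^k\to\bar\Sigma\ \text{continuous}}\ \min_{u\in S^k}H_u(s(u)).$$
The map $s$ may depend on all the disorder in any way. The sequence $\Lambda_k$ is nonincreasing in $k$.

**Theorem 2 (continuity alone forces ALG).** *For every $\xi$ and $\varepsilon>0$ there are $K,c>0$ such that w.o.p.*
$$|\Lambda_k-\mathrm{ALG}|\le\varepsilon\qquad\text{for all }K\le k\le cN .$$

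**Corollary 3.** *For every $\xi$ and $\varepsilon>0$ there is $C$ such that the following holds for all $N\ge C$ and all $L\ge1$. Let $\mathsf A(J)\in\bar\Sigma$ be either an $L$-Lipschitz function of $J$, or the projection onto $\bar\Sigma$ of a polynomial map $\mathsf p$ of degree at most $L$ with $\mathbb E|\mathsf p(J)|^2\le L^2$. Then*
$$\mathbb P\big(H(\mathsf A(J))\le\mathrm{ALG}+\varepsilon\big)\ge(NL)^{-C}.$$

Here $L$ is unrestricted. Exceeding ALG with exponentially small failure probability therefore requires an exponentially large $L$.

In spherical models we can treat the whole range of degrees. Let $\mathsf H_j$ denote homology with coefficients in any field. For even $\xi$, the Lusternik–Schnirelmann values are
$$\lambda_j=\sup\{E:\operatorname{gen}X_E\ge j\},\qquad1\le j\le N .$$
They are critical values of $H$, and for a quadratic form they are its eigenvalues. Define the semicircle quantile $\mathrm{sc}(\alpha)\in[-1,1]$ by $\frac2\pi\int_{\mathrm{sc}(\alpha)}^1\sqrt{1-x^2}\,dx=\alpha$.

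**Theorem 4 (barcodes and a nonlinear semicircle law).** *In the spherical case, for every $\xi$ and $\varepsilon>0$ there is $K$ such that w.o.p., for all $K\le j\le N-K$:*

*(a) for every $E$, the map $\mathsf H_j(X_E)\to\mathsf H_j(X_{E-\varepsilon})$ is zero, so every bar of degree $j$ has length at most $\varepsilon$;*

*(b) if $\xi$ is even, then $|\lambda_j-\mathrm{ALG}\cdot\mathrm{sc}(j/N)|\le\varepsilon$.*

Thus the empirical distribution of the $\lambda_j$ converges to the semicircle law on $[-\mathrm{ALG},\mathrm{ALG}]$, while $\lambda_1\to\mathrm{OPT}$. The gap $\mathrm{OPT}>\mathrm{ALG}$ occurs exactly when this spectrum has outliers.

The last theorem is deterministic. Call a symmetric matrix $Q$ with entries in $[0,1]$ and unit diagonal *ultrametric* if $Q_{il}\ge\min(Q_{ij},Q_{jl})$ for all $i,j,l$.

**Theorem 5 (an ultrametric Borsuk–Ulam theorem).** *Let $X=-X\subset S^{N-1}$ be compact with $\operatorname{gen}X>K\ge1$. For every ultrametric $n\times n$ matrix $Q$ there are $x_1,\dots,x_n\in X$ with*
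$$\max_{i,j}|x_i\cdot x_j-Q_{ij}|\le18\sqrt{\log(2n)/K}.$$
*Every other symmetric matrix with entries in $[0,1]$ and unit diagonal is avoided, by a fixed margin, by sets of arbitrarily large genus.*

So in any sign-symmetric problem on the sphere, a forbidden ultrametric pattern of solutions bounds the genus of the solution set.

### 1.4 Method and conventions

A topological obstruction forces the existence of a martingale that ends in the solution set and always diffuses in at least $K$ directions (§2). A uniform Hessian bound shows that such a martingale gains at most $\mathrm{ALG}+o_K(1)$ in energy (§§3–4). Section 5 gives the matching constructions.

Several ingredients have known antecedents. The Morse theory of $K$-convex functions is due to Sha [Sh] and Wu [Wu]; see also [HL]. The random walk game of §2 is modelled on control representations of geometric flows [ST, KS]. The control problem of §3 is a variant of that in [AMS]. Uniform Hessian bounds are central in [Su2], and an analogue of the clock in §4 appears in [HS2]. The conditioning argument of §5 goes back to [Bo].

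Constants $C$ depend only on $\xi$ unless stated otherwise. Besides Gaussian concentration, we use two standard facts.

* **(G1)** For $k\le N$, the supremum of $\|\nabla^iH_u(y)\|_{\rm op}$ over $|u|\le1$, $|y|\le2$ and $i\le3$ is at most $C$, in expectation and w.o.p. This is the usual net bound on injective norms of Gaussian tensors.
* **(G2)** For fixed $|u|,|y|\le1$, the Hessian of $F(u,y):=H_u(y)$ is a $CN^{-1/2}$-Lipschitz function of the disorder, in Frobenius norm.

## 2. From topology to martingales

**Lemma 2.1.** *Let $f$ be smooth on an open set $O\subset\mathbb R^d$, and suppose that $\nabla^2f$ has at most $m$ nonpositive eigenvalues at every point. Let $\{f\le c\}$ be compact, and let $X\subset\{f<c\}$ be compact.*

*(i) There is a compact set $W$, with $X\subset W\subset\{f<c\}$, that is homotopy equivalent to a CW complex of dimension at most $m$.*

*(ii) If $O$ and $X$ are symmetric, $f$ is even and $0\notin\{f<c\}$, then $\operatorname{gen}X\le m+1$.*

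*Proof.* On $\{f<c\}$, approximate $f$ in $C^2$ by a Morse function. Take for $W$ a regular sublevel set of this function, at a level between $\max_Xf$ and $c$. Its critical points have index at most $m$, which gives (i) by [Mi, Theorem 3.5].

For (ii), do the same on the manifold $\{f<c\}/\pm$. The double cover $W\to W/\pm$ is classified by a map to $\mathbb{RP}^\infty$. By cellular approximation this map can be taken into $\mathbb{RP}^m$. It lifts to an odd map $W\to S^m$. ∎

Let $\mathcal A_K$ be the set of symmetric matrices $a$ with $0\preceq a\preceq I/K$ and $\operatorname{Tr}a=1$. It is the convex hull of the matrices $\Pi/K$, where $\Pi$ is an orthogonal projection of rank $K$.

A *$K$-diffuse martingale* is a continuous martingale $Y$ with deterministic $Y_0$ such that:

* $Y$ is constant after an integrable stopping time $T$;
* for $t<T$, $d\langle Y\rangle_t=a_t\,dt$ with $a_t\in\mathcal A_K$.

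Such a martingale is bounded in $L^2$. Hence if $Y_T$ lies in a compact set $X$, then $Y$ stays in $\operatorname{conv}X$.

**Proposition 2.2.** *(a) If $X=-X\subset\mathbb R^d$ is compact and $\operatorname{gen}X>K$, there is a $K$-diffuse martingale with $Y_0=0$ and $Y_T\in X$.*

*(b) If $X\subset\mathbb R^{K+1}\times\mathbb R^N$ is the graph of a continuous map $S^K\to\mathbb R^N$, there is a $K$-diffuse martingale with $Y_0\in\{0\}\times\mathbb R^N$ and $Y_T\in X$.*

*Proof.* In (a) we may assume $0\notin X$, so that $K<d$. Let $\mathcal L=\{0\}$ in (a), and $\mathcal L=\{0\}\times\mathbb R^N$ in (b).

*Step 1: a value function.* For $h>0$, consider walks with a bounded number of steps, of the following kind. At each step, depending on the past, the walker either stops, or chooses orthonormal vectors $e_1,\dots,e_K$ and moves by a uniformly random element of $\{\pm he_i\}$. Let $w_h(y)$ be the infimum of $\mathbb E\operatorname{dist}(\text{endpoint},X)^2$ over walks started at $y$.

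Clearly $w_h=0$ on $X$. Jensen's inequality gives $w_h\ge\operatorname{dist}(\cdot,\operatorname{conv}X)^2$. Translating a walk shows that $\sqrt{w_h}$ is 1-Lipschitz. Concatenating walks gives, for every orthonormal frame,
$$w_h(y)\le\frac1{2K}\sum_{i,\pm}w_h(y\pm he_i).\tag{1}$$

Along a sequence $h\to0$, the functions $w_h$ converge locally uniformly to some $w$. Let $\varphi\ge0$ be a smooth even mollifier. Convolve (1) with $\varphi$, expand to second order, and let $h\to0$. This gives
$$\operatorname{Tr}\big(a\nabla^2(w*\varphi)\big)\ge0\qquad\text{for all }a\in\mathcal A_K.$$

*Step 2: $w$ vanishes somewhere on $\mathcal L$.* Suppose not. Since $w\to\infty$ at infinity, $\inf_{\mathcal L}w>0$. Put $f=w*\varphi+\eta|\cdot|^2$. If $\eta>0$ and the support of $\varphi$ are small, there is $c$ with
$$\max_Xf<c<\inf_{\mathcal L}f.$$
The function $f$ is proper. The sum of the $K$ smallest eigenvalues of $\nabla^2f$ is positive, so Lemma 2.1 applies with $m=K-1$.

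In case (a), $f$ is even, and we get $\operatorname{gen}X\le K$, a contradiction. In case (b), $W$ misses $\mathcal L$. The identity of $S^K$ then factors as $S^K\to X\subset W\to S^K$, where the last map is $(u,y)\mapsto u/|u|$. This is impossible because $\mathsf H_K(W)=0$.

*Step 3: passage to the limit.* Take $y\in\mathcal L$ with $w(y)=0$, and walks $Y^h$ from $y$ whose cost tends to zero. Let each step take time $h^2$, and let $T_h$ be the stopping time. Then $\mathbb ET_h=\mathbb E|Y^h_{T_h}-y|^2$ is bounded. The jumps have size $h$, and until $T_h$ the predictable covariance $A^h$ has increments in $h^2\mathcal A_K$.

By the standard compactness theorems for martingales [JS, Chapters VI and IX], $(Y^h,A^h,T_h)$ has a subsequential limit in law $(Y,A,T)$, in which $Y$ is a continuous martingale with bracket $A$. We have $\operatorname{Tr}A_t=t\wedge T$. Since $\mathcal A_K$ is closed and convex, $A'_t\in\mathcal A_K$ for almost every $t<T$. Fatou's lemma gives $\mathbb ET<\infty$ and $Y_T\in X$. ∎

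**Proof of Theorem 5.** Put $\eta=6\sqrt{\log(2n)/K}$. We may assume $3\eta<1$, since otherwise we can take all $x_i$ equal.

Let $Y$ be given by Proposition 2.2(a). For each $t\in[0,1]$, the condition $Q_{ij}\ge t$ is an equivalence relation. We can therefore construct copies $Y^1,\dots,Y^n$ of $Y$ by successive branching, so that $Y^i$ and $Y^j$ agree until time $Q_{ij}$ and then evolve conditionally independently. The processes
$$|Y^i_t|^2-t\wedge T^i\quad(0\le t\le2),\qquad Y^i_t\cdot Y^j_t-|Y^i_{Q_{ij}}|^2\quad(i\ne j,\ Q_{ij}\le t\le2)$$
are continuous martingales starting at zero. Their brackets are at most $8/K$, because $|Y^i|\le1$ and $a_t\preceq I/K$. So all of them stay in $[-\eta,\eta]$ with probability at least $1-2n^2e^{-K\eta^2/16}>0$.

On this event $T^i<2$, and $|T^i-1|\le\eta$ because $|Y^i_{T^i}|=1$. Hence $\big||Y^i_t|^2-t\big|\le2\eta$ for $t\le1$. The points $x_i=Y^i_2\in X$ then have overlaps within $3\eta$ of $Q$.

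For the converse, consider the image of $S^K$ under the odd map $u\mapsto L^{-1/2}(u^{\otimes3^l})_{l=1}^L$. It has genus greater than $K$. Its overlaps are $\chi(u\cdot v)$, where $\chi(t)=L^{-1}\sum_lt^{3^l}$.

Given three points, let $t=\min(u_1\cdot u_2,u_2\cdot u_3)$, and suppose $\chi(t)\ge1/L$. Then $t\ge4/5$, and so $u_1\cdot u_3\ge2t^2-1\ge t^9$. It follows that
$$\chi(u_1\cdot u_3)\ge\chi(t)-2/L.$$
For $L$ large, independently of $K$, this excludes a neighbourhood of any given $Q$ with $0\le Q_{13}<\min(Q_{12},Q_{23})$. ∎

## 3. A control formula for ALG

A *pair* $(M,Z)$ consists of two martingales on $[0,1]$ in a common filtration, with these properties:

* $Z$ is continuous, $Z_0=0$ and $\langle Z\rangle_t=\xi'(t)$;
* $M$ is right-continuous, with $\mathbb EM_1^2=1$ in the spherical case and $M_1\in\{\pm1\}$ in the Ising case.

The pair is *$\delta$-feasible* if $\mathbb EM_t^2\ge t-\delta$ for all $t$.

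**Lemma 3.1.** *(a) For every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-feasible pair has $\mathbb EM_1Z_1\le\mathrm{ALG}+\varepsilon$.*

*(b) For every $\delta>0$, some $\delta$-feasible pair has $\mathbb EM_1Z_1\ge\mathrm{ALG}-\delta$.*

*Proof. Spherical case.* For (b), let $M$ be a Brownian motion and $Z=\int\sqrt{\xi''}\,dM$.

For (a), take a partition of $[0,1]$ and write $\Delta_j$ for increments over its $j$th interval. The numbers $b_j=(\Delta_j\xi'/\Delta_jt)^{1/2}$ are nondecreasing and at most $\sqrt{\xi''(1)}$. With $q(t)=\mathbb EM_t^2$,
$$\mathbb EM_1Z_1\le\frac12\sum_j\Big(b_j\Delta_jq+\frac{\Delta_j\xi'}{b_j}\Big)\le\sum_j\sqrt{\Delta_j\xi'\,\Delta_jt}+\frac\delta2\sqrt{\xi''(1)}.$$
The second inequality is summation by parts, using $q(t)-t\ge-\delta$, $q(0)\ge0$ and $q(1)=1$. Now refine the partition.

*Ising case.* We use the representation of Auffinger and Chen [AC]:
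$$\Phi(0,0)=\sup_{|v|\le1}\mathbb E\Big[\Big|Z_1+\int_0^1\xi''\zeta v\,dt\Big|-\frac12\int_0^1\xi''\zeta v^2dt\Big],$$
where $v$ is progressively measurable. It holds in any filtration and for every nonnegative step function $\zeta$. Indeed, Itô's formula along $Z+\int\xi''\zeta v$ shows that the expectation equals $\Phi(0,0)-\frac12\mathbb E\int\xi''\zeta(v-\partial_x\Phi)^2$, and $|\partial_x\Phi|\le1$.

Write the absolute value as a maximum over a random sign $M_1$, and put $M_t=\mathbb E[M_1\mid\mathcal F_t]$. For fixed $M_1$ the optimal control is $v=M$. Hence
$$\mathsf P(\zeta)=\sup_{(M,Z)}\Big\{\mathbb EM_1Z_1+\frac12\int_0^1\xi''\zeta\,(\mathbb EM_t^2-t)\,dt\Big\}.\tag{2}$$
Choosing a nearly optimal $\zeta$ proves (a).

For (b), divide $[0,1]$ into $n\ge2/\delta$ equal intervals $I_j$, and put $c_j=\int_{I_j}\xi''(\mathbb EM_t^2-t)\,dt$. The attainable vectors $(\mathbb EM_1Z_1,c_1,\dots,c_n)$ form a bounded convex set, since pairs can be mixed by a coin tossed at time zero. If $M$ is a random sign, constant in time, then all $c_j>0$. So Slater's condition holds, and Lagrange duality together with (2) gives
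$$\sup\{\mathbb EM_1Z_1:\text{all }c_j\ge0\}=\inf\{\mathsf P(\zeta):\zeta\ge0\text{ constant on each }I_j\}\ge\mathrm{ALG}.$$
If $c_j\ge0$, then $\mathbb EM_t^2\ge t$ somewhere in $I_j$. Since $\mathbb EM_t^2$ is nondecreasing, a pair with all $c_j\ge0$ is $\delta$-feasible. ∎

## 4. Diffuse martingales cannot exceed ALG

In this section $k\ge0$ and $K\ge2$ are fixed as $N\to\infty$. Recall that $F(u,y)=H_u(y)$ on $\mathbb R^{k+1}\times\mathbb R^N$. For $z\in[1/K,K]^N$ with mean $\bar z$, define the diagonal matrix
$$D(u,y,z)=\xi'(|y|^2)\,\bar z\,I_{k+1}\ \oplus\ \operatorname{diag}\big(z_i^{-1}+|u|^2\xi''(|y|^2)\,\bar z\big)_{i\le N}.$$

**Lemma 4.1.** *W.o.p., for all $|u|,|y|\le1$ and all $z\in[1/K,K]^N$,*
$$\Psi(u,y,z):=\max_{a\in\mathcal A_K}\operatorname{Tr}\big(a(\nabla^2F(u,y)-D(u,y,z))\big)\le C\sqrt{\log K/K}.$$

*Proof.* Fix $(u,y,z)$, and put $\alpha^2=|u|^2\xi''(|y|^2)$ and $\beta^2=\xi'(|y|^2)$. On the subspace $\{(v,x):v\perp u,\ x\perp y\}$, the quadratic form of $\nabla^2F$ is
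$$G(v,x)=x^{\mathsf T}\nabla^2H_u(y)\,x+2\,x\cdot\nabla H_v(y).$$
Its two terms are independent, and its covariance is
$$\mathbb E\,G(v,x)G(v',x')=\big(2\alpha^2(x\cdot x')^2+4\beta^2(x\cdot x')(v\cdot v')\big)/N.$$

Restrict to $|x|=\cos\phi$ and $|v|=\sin\phi$, and put $r=\alpha^2\cos^2\phi+\beta^2\sin^2\phi$. On this set,
$$\mathbb E\big(G(v,x)-G(v',x')\big)^2\le\frac4N\big(r|x-x'|^2+\beta^2|v-v'|^2\big),$$
and the quadratic form of $D$ equals $\sum_ix_i^2/z_i+r\bar z$.

Let $g,g'$ be independent standard Gaussian vectors. By the Sudakov–Fernique inequality, the expected maximum of the form $\nabla^2F-D$ on this set is at most
$$\mathbb E\sup_{x\in\mathbb R^N}\Big[2\sqrt{r/N}\,g\cdot x-\sum_i\frac{x_i^2}{z_i}\Big]-r\bar z+\frac{2\beta\,\mathbb E|g'|}{\sqrt N}\le2\beta\sqrt{\frac{k+1}N}.$$
Here we used that the supremum equals $rN^{-1}\sum_iz_ig_i^2$.

Now apply Gaussian concentration on a grid of $N$ values of $\phi$, and use (G1) between grid points. This shows that the top eigenvalue of $\nabla^2F-D$ on the subspace has expected positive part $o(1)$, uniformly in $(u,y,z)$.

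The quantity $\Psi$ is the mean of the top $K$ eigenvalues of $\nabla^2F-D$. The subspace has codimension at most two, and $D\succeq0$. Interlacing and (G1) therefore give $\mathbb E\Psi\le C/K+o(1)$.

Since $\|a\|_{\rm F}\le K^{-1/2}$, (G2) shows that $\Psi$ is $C(KN)^{-1/2}$-Lipschitz in the disorder. Thus
$$\mathbb P(\Psi>\mathbb E\Psi+t)\le e^{-KNt^2/C}.$$
Take a net of mesh $K^{-3}$, Euclidean in $(u,y)$ and in the sup norm in $z$. It has at most $K^{CN}$ points. On the event (G1), passing to the nearest net point changes $\Psi$ by at most $C/K$. A union bound finishes the proof. ∎

**Proposition 4.2.** *For every $\varepsilon>0$ there is $K$ such that, for each fixed $k$, the following holds w.o.p. Every $K$-diffuse martingale $Y=(U,V)$ in $\{|u|\le1\}\times\bar\Sigma$ with $U_0=0$ or $V_0=0$ satisfies*
$$\mathbf E\,F(Y_T)\le\mathrm{ALG}+\varepsilon.$$
*Here $\mathbf E$ is expectation over the martingale, with the disorder fixed.*

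*Proof.* Work on the event of Lemma 4.1. Note that $F(Y_0)=0$ and $\mathbf ET\le\mathbf E|Y_T|^2\le2$. Let $a^{uu}$ and $a^{yy}$ be the diagonal blocks of $a_t$, and define
$$\sigma_i=(Na^{yy}_{ii})^{1/2},\qquad\bar\sigma=\frac1N\sum_i\sigma_i,\qquad r=\xi'(|V|^2)\operatorname{Tr}a^{uu}+|U|^2\xi''(|V|^2)\operatorname{Tr}a^{yy}.$$
Then $N^{-1}\sum_i\sigma_i^2\le1$ and $r\le C$.

*Step 1: the energy gain.* We have $\operatorname{Tr}(aD)=N^{-1}\sum_i(\sigma_i^2/z_i+rz_i)$. Let $z_i$ be $\sigma_i/\sqrt r$ truncated to $[1/K,K]$, with $z_i=K$ if $r=0$. Then
$$\sigma_i^2/z_i+rz_i\le2\sigma_i\sqrt r+(\sigma_i^2+r)/K.$$
Itô's formula and Lemma 4.1 give
$$\mathbf EF(Y_T)\le\mathbf E\int_0^T\bar\sigma\sqrt r\,dt+C\sqrt{\log K/K}.\tag{3}$$

*Step 2: the clock.* Let $\tau_t=\int_0^tr$ and $\chi(u,y)=|u|^2\xi'(|y|^2)$. Then $\chi(Y_0)=0$. Because $a\preceq I/K$, we have $\frac12\operatorname{Tr}(a\nabla^2\chi)=r+O(1/K)$, and the martingale part of $\chi(Y)$ has bracket at most $CT/K$. By Doob's inequality,
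$$\Delta:=\sup_{t\le T}|\tau_t-\chi(Y_t)|\qquad\text{satisfies}\qquad\mathbf E\Delta\le CK^{-1/2}.\tag{4}$$

*Step 3: a random coordinate gives a pair.* Enlarge the probability space as follows. At time zero, reveal a uniform index $\iota\in\{1,\dots,N\}$ independent of $Y$. At time $T$, use fresh randomness to draw $V^*\in\Sigma$ with conditional mean $V_T$.

Let $m_t$ be $\sqrt N$ times the $\iota$th coordinate of $V_t$ for $t<T$, and of $V^*$ for $t\ge T$. This is a martingale. Set $\sigma_i=0$ and $r=1$ after time $T$. On a further extension there is a Brownian motion $B$ such that the continuous martingale part of $m$ is $\int\sigma_\iota\,dB$. Define
$$\theta_t=\inf\{s:\tau_s>\xi'(t)\},\qquad Z_t=\int_0^{\theta_t}\sqrt r\,dB,\qquad M_t=m_{\theta_t}\ \ (t<1),\qquad M_1=m_\infty.$$
By optional sampling, $(M,Z)$ is a pair in the time-changed filtration, with the full $\sigma$-field at $t=1$. The times $\theta_t$ do not depend on $\iota$.

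We check feasibility. On $\{\theta_t<T\}$,
$$\xi'(t)=\tau_{\theta_t}\le\xi'(|V_{\theta_t}|^2)+\Delta .$$
Since $\xi'$ is convex and vanishes at zero, this gives $|V_{\theta_t}|^2\ge t-(\xi')^{-1}(\Delta)$. On $\{\theta_t\ge T\}$ we use $|V^*|=1$. By Jensen's inequality and (4), the pair is $\delta_K$-feasible, where $\delta_K=(\xi')^{-1}(CK^{-1/2})\to0$ as $K\to\infty$.

*Step 4: conclusion.* We have
$$\mathbf EM_1Z_1=\mathbf E\int_0^{\theta_1\wedge T}\bar\sigma\sqrt r\,dt.$$
Also $\tau_T\le\xi'(1)+\Delta$. By Cauchy–Schwarz, the remaining part of the integral in (3) has expectation at most $(\mathbf ET\cdot\mathbf E\Delta)^{1/2}\le CK^{-1/4}$. Apply Lemma 3.1(a) and take $K$ large. ∎

## 5. Spheres of solutions below ALG

**Proposition 5.1.** *For every $\varepsilon>0$ there is $c>0$ such that, with $k=\lfloor cN\rfloor$, the following hold w.o.p.*

*(i) There is a continuous $y:S^k\to\mathbb R^N$ with $\operatorname{dist}(y(u),\Sigma)\le\varepsilon$ and $H_u(y(u))\ge\mathrm{ALG}-\varepsilon$ for all $u$.*

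*(ii) If $\xi$ is even, there is a continuous odd $y:S^k\to\mathbb R^N$ with $\operatorname{dist}(y(u),\Sigma)\le\varepsilon$ and $H(y(u))\ge\mathrm{ALG}-\varepsilon$ for all $u$.*

The proof uses an orthogonalized form of incremental message passing. It does not assume that $\mathsf P$ has a minimizer.

*Proof. Step 1: a scalar model.* Fix a small $\delta>0$ and a pair as in Lemma 3.1(b). Extend $Z$ past time 1 with independent increments and bracket $\xi'$, and keep $M$ constant after time 1. Define
$$t_0=0,\qquad t_j=2\delta+\mathbb EM_{t_{j-1}}^2,$$
and let $n$ be the first index with $t_n\ge1$. Feasibility gives $t_j\ge t_{j-1}+\delta$ for $j\le n$. Also $t_n\le t_{n+1}=1+2\delta$.

Let $g_0$ be an independent standard Gaussian, and put
$$\nu_j=\sqrt{\xi'(t_j)-\xi'(t_{j-1})},\qquad g_j=\frac{Z_{t_j}-Z_{t_{j-1}}}{\nu_j}\quad(1\le j\le n),$$
$$R_j=\sqrt{2\delta}\,g_0+M_{t_{j-1}}\quad(1\le j\le n+1).$$
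Then
$$\mathbb ER_iR_j=t_{\min(i,j)},\qquad\mathbb E\Big[R_{n+1}\sum_{j=1}^n\nu_jg_j\Big]\ge\mathrm{ALG}-\delta.\tag{5}$$
In the Ising case, also $\mathbb E(|R_{n+1}|-1)^2\le2\delta$.

Each $g_j$ is a standard Gaussian independent of $(R_1,\dots,R_j,g_1,\dots,g_{j-1})$. Sampling successively from conditional laws, we may therefore realize
$$R_j=f_j(\omega,g_1,\dots,g_{j-1}),$$
where $\omega$ is a finite-dimensional standard Gaussian vector independent of $g_1,\dots,g_n$.

Add a coordinate $\omega_0$ to $\omega$, and replace $f_j(\cdot)$ by $\operatorname{sgn}(\omega_0)f_j(\operatorname{sgn}(\omega_0)\,\cdot)$. This makes each $f_j$ odd and preserves all the moments above. Finally, replace each $f_j$ by an odd Lipschitz function within $\eta$ of it in $L^2$. Below, the constants in $O(\eta)$ may depend on $\delta$ and the pair, but not on $\eta$.

*Step 2: the iteration.* Let the seed $\boldsymbol\omega$ consist of $N$ independent copies of $\omega$, and apply the $f_j$ coordinatewise. Start from $m_0=0$. Let $\Pi_j$ be the projection onto the orthogonal complement of $m_1,\dots,m_j$. Define
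$$y_j=N^{-1/2}f_j\big(\boldsymbol\omega,\sqrt Nb_1/\nu_1,\dots,\sqrt Nb_{j-1}/\nu_{j-1}\big)\qquad(j\le n+1),$$
$$m_j=m_{j-1}+\sqrt{t_j-t_{j-1}}\,\frac{\Pi_{j-1}y_j}{|\Pi_{j-1}y_j|},\qquad b_j=\Pi_j\big(\nabla H(m_j)-\nabla H(m_{j-1})\big)\qquad(j\le n).$$
If a denominator vanishes, use any measurably chosen unit vector in the range of $\Pi_{j-1}$. By construction, $m_i\cdot m_j=t_{\min(i,j)}$ exactly. The output is $y=y_{n+1}$.

Given $\boldsymbol\omega,b_1,\dots,b_{j-1}$, the points $m_1,\dots,m_j$ are fixed and $b_j$ is a linear function of $J$. For fixed such points, $v\perp m_1,\dots,m_j$ and $i,l\le j$,
$$\operatorname{Cov}\big(v\cdot\nabla H(m_l),\,v'\cdot\nabla H(m_i)\big)=\xi'(m_l\cdot m_i)\,v\cdot v'/N .$$
Since $m_j\cdot m_i=m_{j-1}\cdot m_i$ for $i<j$, the linear functionals defining $b_j$ are orthogonal to all those revealed earlier. So, conditionally, $b_j\sim\mathcal N(0,\nu_j^2\Pi_j/N)$. We can thus write $b_j=\nu_j\Pi_j\mathbf g_j/\sqrt N$, with standard Gaussian vectors $\mathbf g_j$ independent of each other and of $\boldsymbol\omega$.

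For any fixed $\eta'>0$, w.o.p. $|\mathbf g_j-\Pi_j\mathbf g_j|\le\eta'\sqrt N$. Since the $f_j$ are Lipschitz, Bernstein's inequality and (5) give, w.o.p.,
$$y_i\cdot y_j=t_{\min(i,j)}+O(\eta),\qquad y\cdot\sum_jb_j\ge\mathrm{ALG}-\delta-O(\eta),\qquad\operatorname{dist}(y,\Sigma)\le\sqrt{2\delta}+O(\eta).$$
The matrix $(t_{\min(i,j)})_{i,j\le n}$ is nonsingular, and Gram–Schmidt coefficients depend smoothly on a nonsingular Gram matrix. For small $\eta$ it follows that $|m_j-y_j|=O(\eta)$ and $|\Pi_{j-1}y_j|\ge\sqrt\delta/2$ for $j\le n$.

Given $\boldsymbol\omega$ and all the $b_j$, the variable $H(y)$ is Gaussian. Its variance is at most $\xi(|y|^2)/N$, and its mean is
$$\sum_j\frac{\xi'(y\cdot m_j)-\xi'(y\cdot m_{j-1})}{\nu_j^2}\;y\cdot b_j=y\cdot\sum_jb_j+O(\eta).$$
Choose $\delta$ and then $\eta$ small. Then w.o.p. the run is *good*, meaning that
$$H(y)\ge\mathrm{ALG}-\varepsilon/2,\qquad\operatorname{dist}(y,\Sigma)\le\varepsilon/2,\qquad|\Pi_{j-1}y_j|\ge\sqrt\delta/2\quad(j\le n).$$

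*Step 3: spheres of runs.* For (i), let $y(u)$ be the output for $(H_u,\boldsymbol\omega)$. For (ii), let it be the output for $(H,\boldsymbol\omega_u)$, where $\boldsymbol\omega_u=\sum_iu_i\boldsymbol\omega^{(i)}$ with independent seeds $\boldsymbol\omega^{(i)}$. For each fixed $u\in S^k$, the run is good with probability at least $1-e^{-c_1N}$, where $c_1>0$ does not depend on $k$.

For $k\le N$, w.o.p. (G1) holds and $u\mapsto\boldsymbol\omega_u/\sqrt N$ has bounded operator norm. On this event, each operation in Step 2 is Lipschitz, uniformly in $N$, as long as the denominators exceed $\sqrt\delta/4$.

By induction on $j$, there is $\rho>0$, independent of $N$ and $k$, with the following property. If the run at $u_0$ is good, then on $\{|u-u_0|\le\rho\}$ the denominators exceed $\sqrt\delta/4$, the output is continuous in $u$, and it satisfies the required bounds.

Take a $\rho/2$-net of $S^k$ with at most $(5/\rho)^{k+1}$ points. If $c$ is small, then w.o.p. the runs at all net points are good. This proves (i), and (ii) except for oddness. If $\xi$ is even, then $\nabla H$ is odd, so negating the seed negates every $y_j$, $m_j$ and $b_j$. ∎

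## 6. Proofs of Theorems 1 and 2 and Corollary 3

In these proofs we rename constant multiples of $\varepsilon$ at the end.

**Proof of Theorem 2.** Take $K$ from Proposition 4.2. Given a continuous $s:S^K\to\bar\Sigma$, apply Proposition 2.2(b) to its graph. The resulting martingale gives
$$\min_uH_u(s(u))\le\mathbf EF(Y_T)\le\mathrm{ALG}+\varepsilon .$$
Thus $\Lambda_K\le\mathrm{ALG}+\varepsilon$.

Projecting the map of Proposition 5.1(i) onto $\bar\Sigma$ and using (G1) gives $\Lambda_{\lfloor cN\rfloor}\ge\mathrm{ALG}-C\varepsilon$. Monotonicity in $k$ finishes the proof. ∎

**Proof of Theorem 1(a).** Let $\bar X=\{x\in\bar\Sigma:H(x)\ge\mathrm{ALG}+2\varepsilon\}$, and take $K$ from Proposition 4.2. If $\operatorname{gen}\bar X>K$, Proposition 2.2(a) gives a $K$-diffuse martingale $V$ from $0$ to $\bar X$. This contradicts Proposition 4.2 with $k=0$ and $U\equiv1$. So $\operatorname{gen}\bar X\le K$, which settles the spherical case.

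In the Ising case, let $H^\circ$ be the multilinear part of $H$, consisting of the terms with distinct indices. Only $O(N^{p-1})$ tuples of length $p$ have a repeated index. Hence the increments of $(H-H^\circ)(v/\sqrt N)$, for $v\in[-1,1]^N$, have standard deviation at most $C\|v-v'\|_\infty/N$. Dudley's bound and concentration give $\sup_{\bar\Sigma}|H-H^\circ|\le\varepsilon$ w.o.p.

On any face, $H^\circ$ attains its minimum at a vertex. Therefore $X_{\mathrm{ALG}+4\varepsilon}\subset\bar X$. ∎

**Proof of Theorem 1(b).** Take $y$ from Proposition 5.1(ii). In the spherical case, use $y/|y|$ and (G1).

In the Ising case, restrict to a subsphere so that $k\le\varepsilon^2N$. Approximate $y$ by a smooth odd map and add a small generic linear map. By transversality, no $k+1$ coordinates of the new map $\tilde y$ vanish at the same point of $S^k$. By compactness there is $\kappa>0$ such that, at each $u$, at most $k$ coordinates satisfy $|\tilde y_i(u)|<\kappa$.

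Let $\sqrt N s_i(u)$ be $\tilde y_i(u)/\kappa$ truncated to $[-1,1]$. The map $s$ is continuous and odd. The point $s(u)$ lies in a face of dimension at most $k$ that contains a vertex nearest to $\tilde y(u)$. Every vertex of this face is within $2\varepsilon+2\sqrt{k/N}\le4\varepsilon$ of $y(u)$. By (G1), $s$ maps into $X_{\mathrm{ALG}-C\varepsilon}$. ∎

**Proof of Corollary 3.** Let $k$ be the constant $K$ of Theorem 2 for $\varepsilon/2$. Constants here may depend on $k$. Let $J_u$ be the disorder of $H_u$, and put $s(u)=\mathsf A(J_u)$.

We claim that $s$ is $(NL)^C$-Lipschitz with probability at least $3/4$. For Lipschitz $\mathsf A$, apply Markov's inequality to $\sum_i|J^{(i)}|^2$. For polynomials, Markov's inequality bounds the $L^2(S^k)$ norm of $u\mapsto\mathsf p(J_u)$ by $2L$. The Nikolskii and Bernstein inequalities on $S^k$ then bound its Lipschitz constant by $CL^{2+k/2}$.

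So, with probability at least $1/2$, the function $u\mapsto H_u(s(u))$ is $(NL)^C$-Lipschitz and is at most $\mathrm{ALG}+\varepsilon/2$ somewhere. It is then at most $\mathrm{ALG}+\varepsilon$ on a cap of normalized volume at least $(NL)^{-C'}$. Take expectations, using that each $J_u$ has the law of $J$. ∎

## 7. Barcodes and the semicircle law

Let $\mu_1(y)\ge\dots\ge\mu_N(y)$ be the eigenvalues of the Euclidean Hessian $\nabla^2H(y)$.

**Lemma 7.1.** *For every $\varepsilon>0$ there is $K$ such that w.o.p., for all $|y|\le1$ and $K\le i\le N-K$,*
$$\big|\mu_i(y)-2\sqrt{\xi''(|y|^2)}\,\mathrm{sc}(i/N)\big|\le\varepsilon .$$

*Proof.* On a hyperplane orthogonal to $y$, the Hessian is $\sqrt{\xi''(|y|^2)}$ times a GOE matrix with off-diagonal variance $1/N$. Wigner's theorem, convergence of the extreme eigenvalues and interlacing give
$$\mathbb E\mu_i(y)=2\sqrt{\xi''(|y|^2)}\,\mathrm{sc}(i/N)+o(1),$$
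uniformly in $y$ and $2\le i\le N-1$.

By (G2) and the Hoffman–Wielandt inequality, the mean of $m$ consecutive eigenvalues is $C(mN)^{-1/2}$-Lipschitz in $J$. It is therefore within $\varepsilon/3$ of its expectation with probability at least $1-2e^{-mN\varepsilon^2/C}$.

For a large fixed $m$, we may take a union bound over all such windows of indices and over an $\varepsilon/C$-net of the ball. Then (G1) extends the estimate to all $y$. Finally, $\mu_i$ lies between the means over the windows just before and just after $i$. Take $K=m+2$. ∎

**Proof of Theorem 4.** Work on the event of Lemma 7.1, and fix $j$ with $K+5\le j\le N-K-5$. Choose a polynomial $A$ with $A(0)=0$ and $|A'-\sqrt{\xi''}|\le\varepsilon/2$ on $[0,1]$. On the closed unit ball, define
$$A_\pm(q)=\mathrm{sc}(j/N)A(q)\pm2\varepsilon q,\qquad f_+(y)=A_+(|y|^2)-H(y),\qquad f_-(y)=H(y)-A_-(|y|^2).$$
Then
$$f_++f_-=4\varepsilon|y|^2\ge0,\qquad f_\pm(0)=0,\qquad|A_\pm(1)-\mathrm{ALG}\cdot\mathrm{sc}(j/N)|\le3\varepsilon .$$

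For large $N$, Lemma 7.1 gives
$$2A_-'(|y|^2)<\mu_{j+5}(y)\le\mu_{j-5}(y)<2A_+'(|y|^2).$$
The Hessian of $A_\pm(|y|^2)$ is $2A_\pm'I$ plus a matrix of rank at most one. So at every point of the ball,

* $\nabla^2f_+$ has at most $m_+=j-5$ nonpositive eigenvalues;
* $\nabla^2f_-$ has at most $m_-=N-j-4$ nonpositive eigenvalues.

**Claim.** *Let $X\subset S^{N-1}\cap\{f_\pm<c\}$ be compact. Every cycle in $X$ of dimension greater than $m_\pm$ bounds in $\{|y|\le1,\ f_\pm<c\}$. If $\xi$ is even, $X=-X$ and $c=0$, then $\operatorname{gen}X\le m_\pm+1$.*

To see this, choose $\rho<1$ so that $tX\subset\{f_\pm<c\}$ for all $t\in[\rho,1]$. Add to $f_\pm$ a smooth, nonnegative, convex radial function that vanishes for $|y|\le\rho$ and tends to infinity at the unit sphere. This does not increase the number of nonpositive Hessian eigenvalues. Now apply Lemma 2.1 to $\rho X$ in the open ball.

*Part (a).* Suppose a $j$-cycle $z$ in $X_E$ does not bound in $X_{E-5\varepsilon}$. The latter set is compact and semialgebraic. By Alexander duality, there is an $(N-2-j)$-cycle $z'$ in $S^{N-1}\setminus X_{E-5\varepsilon}$ whose linking number with $z$ is nonzero.

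Put $c=A_+(1)-E+\varepsilon$. Then $f_+<c$ on $z$, and $f_-<E-5\varepsilon-A_-(1)=-c$ on $z'$. By the claim, $z$ bounds in $\{f_+<c\}$ and $z'$ bounds in $\{f_-<-c\}$. These two subsets of the ball are disjoint, because $f_++f_-\ge0$.

The linking number of two cycles in the sphere equals, up to sign, the intersection number of chains that they bound in the ball. So it is zero, a contradiction.

*Part (b).* If $E>A_+(1)$, then $f_+<0$ on $X_E$, and the claim gives $\operatorname{gen}X_E\le j-4$. Hence $\lambda_j\le A_+(1)$.

If $E<A_-(1)$, then $f_-<0$ on $\{x\in S^{N-1}:H(x)\le E\}$, so this set has genus at most $N-j-3$. Its union with $X_E$ is the sphere, which has genus $N$. Therefore $\operatorname{gen}X_E\ge j$, and $\lambda_j\ge A_-(1)$.

Replacing $\varepsilon$ by $\varepsilon/5$ completes the proof. ∎

## 8. What remains open

The constant $K$ depends on $\varepsilon$, and our results do not determine the topology in the lowest degrees. In particular, they do not decide whether two distant near-maximizers of a pure spherical model can be joined by a path that stays above $\mathrm{ALG}+\varepsilon$. We have not identified the Ising analogue of the semicircle law in Theorem 4(b), and we have not treated external fields.
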